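\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,enumerate,amssymb,mathtools,microtype,geometry,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\bK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
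\newcommand{\KK}{\mathrm{KK}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\UC}{\operatorname{UC}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\red}{\mathrm r}
\newcommand{\eps}{\varepsilon}
\newcommand{\asto}{\rightsquigarrow}
\newcommand{\sbe}{\subseteq}

\title[The Baum--Connes conjecture for amenable actions]{The Baum--Connes conjecture for amenable actions and Fell bundles over arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the strong Baum--Connes conjecture for every amenable action of a second countable locally compact group $G$ on a separable C$^*$-algebra. No further hypothesis is placed on the group or on the algebra. This extends the theorems of Higson--Kasparov for amenable groups and of Tu for amenable actions on spaces, and it identifies the amenable actions, up to $\KK^G$-equivalence, with the localising subcategory generated by the compactly induced ones. The proof rests on a multiplicative form of Reiter's condition for noncommutative dynamical systems, which we derive from an entropy estimate valid in every group.

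As applications, we obtain the Universal Coefficient Theorem for saturated Fell bundles with Exel's approximation property over countable groups, whenever it holds over the finite subgroups. We also show that amenable outer actions of any countable torsion-free group on a stable Kirchberg algebra are determined, up to cocycle conjugacy, by their principal bundles over the classifying space.
\end{abstract}

\maketitle

\section{Introduction}

Amenability of noncommutative dynamical systems goes back to Anantharaman-Delaroche \cite{AD}, and its counterpart for Fell bundles is Exel's approximation property (AP) \cite{Exel,EN}. The various definitions are now known to agree \cite{ABF,BC,BEW,OS}, and much of the theory of amenable groups has been carried over to them. Full and reduced crossed products coincide, and nuclearity is preserved. For Fell bundles over discrete groups, Buss and Ferraro \cite{BF} recently characterized amenability by conditional expectations and proved that it behaves under subgroups and extensions as it does for groups.

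Amenability of a group also has a deep consequence in K-theory. By the theorem of Higson and Kasparov \cite{HK}, amenable groups, and more generally groups with the Haagerup property, satisfy the Baum--Connes conjecture in a strong form. Tu \cite{Tu} extended this to amenable groupoids. His theorem covers an action on a C$^*$-algebra $A$ when amenability is witnessed in the center of the multiplier algebra of $A$. For simple $A$ this forces the group to be amenable, although every locally compact group has amenable actions on simple C$^*$-algebras \cite{Suzuki,OS}. The gap is visible in classification theory. Gabe and Szab\'o \cite{GS} classify amenable outer actions of all countable groups on Kirchberg algebras by $\KK^G$, but several of their applications assume the Haagerup property, as does the recent work of Gardella \cite{Gardella} in the stably finite case. Ozawa and Suzuki \cite{OS} considered which objects of $\KK^G$ have an amenable representative, and found an obstruction.

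Our first result closes this gap. Following Meyer and Nest \cite{MN}, let $\CI$ be the localising subcategory of $\KK^G$ generated by the algebras induced from compact subgroups. We refer to the assertion $A\in\CI$ as the \emph{strong Baum--Connes conjecture} for $A$.

\begin{alphthm}\label{thm:A}
Let $G$ be a second countable locally compact group. Every separable amenable $G$-C$^*$-algebra $A$ belongs to $\CI$. In particular, the assembly map
\[
K^{\mathrm{top}}_*(G,A)\longrightarrow K_*(A\rtimes_\red G)
\]
is an isomorphism. Conversely, every object of $\CI$ is $\KK^G$-equivalent to an amenable $G$-C$^*$-algebra.
\end{alphthm}

The group need not be exact, embed coarsely into Hilbert space, or have a $\gamma$-element, so injectivity of the assembly map is part of the problem. The theorem applies to the groups for which the conjecture with coefficients fails \cite{HLS}, and to the recently announced counterexample without coefficients \cite{OAI}.

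The main step is a new characterization of amenability. Let $\Prob(G)\sbe L^1(G)$ be the space of probability densities with the norm metric. For a $G$-C$^*$-algebra $D$, let $\UC(D)$ be the C$^*$-algebra of bounded, uniformly continuous, equivariant maps $\Prob(G)\to D$, with the trivial action. It contains the fixed point algebra $D^G$ as the constant maps. If $G$ is amenable, evaluation along a path of asymptotically invariant densities is an equivariant asymptotic morphism from $\UC(D)$ to $D$. We show that every amenable action behaves as if such a path existed.

\begin{alphthm}\label{thm:B}
For a separable $G$-C$^*$-algebra $A$, the following are equivalent.
\begin{enumerate}[(a)]
\item $A$ is amenable.
\item There are completely positive equivariant asymptotic morphisms
\[
\Phi^D\colon \UC(D)\otimes A\asto D\otimes A,
\]
natural in the $G$-C$^*$-algebra $D$, with $\Phi^D_t(d\otimes a)\to d\otimes a$ for all $d\in D^G$ and $a\in A$.
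\end{enumerate}
\end{alphthm}

The AP supplies completely positive maps, and the difficulty is to make them multiplicative. A vector witnessing the AP can be thought of as a noncommutative random element of $G$. Averages of many independent noncommutative random variables nearly commute, as in mean field theory \cite{RW}, but here the number of variables has to be large compared with the size of their supports. Each new independent variable comes with a new support, over which we have no control. We get around this by arranging the variables in a tree and using the descendants of a vertex to predict the variable at that vertex. All these predictions live in a compact set that is known before their number is chosen. An entropy estimate shows that, along each branch, most of the predictions can be taken almost equivariant. Theorem~\ref{thm:A} then follows by applying Theorem~\ref{thm:B} to a family of Bott elements, and using the Bott periodicity theorem of Higson and Kasparov together with Tu's theorem.

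In the last part of the paper we draw consequences for the Universal Coefficient Theorem (UCT) and for classification.

\begin{alphthm}\label{thm:C}
Let $G$ be a countable discrete group.
\begin{enumerate}[(a)]
\item Let $\cB$ be a separable saturated Fell bundle over $G$ with the AP. If $C^*(\cB_F)$ satisfies the UCT for every finite subgroup $F$, then so does $C^*(\cB)$.
\item Suppose that $G$ is torsion-free. Two amenable outer actions of $G$ on a stable Kirchberg algebra $A$ are cocycle conjugate if and only if their principal $\Aut(A)$-bundles over $BG$ are isomorphic.
\end{enumerate}
\end{alphthm}

For amenable groups, (b) was conjectured by Izumi \cite{Izumi} and follows from the work of Meyer \cite{Meyer} and Gabe--Szab\'o \cite{GS}. An extension of Izumi's conjecture to amenable actions was suggested in \cite{OS}.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} recalls amenability and attaches $\KK^G$-classes to asymptotic morphisms with amenable domain. The entropy estimate is proved in Section~\ref{sec:entropy}, Theorem~\ref{thm:B} in Section~\ref{sec:reiter}, and Theorem~\ref{thm:A} in Section~\ref{sec:BC}. Section~\ref{sec:Fell} treats Fell bundles and Green twisted actions, and Section~\ref{sec:Kirchberg} treats Kirchberg algebras.

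\subsection*{Notations and conventions}
Throughout, $G$ is second countable and locally compact, with unit $e$ and left Haar measure $|\cdot|$. It acts by left translation on $L^1(G)$, and diagonally by left translation on its own powers. A \emph{$G$-algebra} is a C$^*$-algebra with a point-norm continuous action, written $a\mapsto g(a)$. We write $\tilde A$ for the unitization, $\otimes$ for the minimal tensor product, and $\bB(\cE)$ and $\bK(\cE)$ for the adjointable and compact operators on a Hilbert module. Inner products are linear on the right, and $\theta_{v,w}$ is the operator $x\mapsto v\langle w,x\rangle$. We abbreviate ``completely positive contractive'' to cpc, and write Kasparov products as compositions.

\emph{Every limit involving a group element $g$ is meant uniformly for $g$ in compact sets.} We freely use that a bounded net of linear maps which converges pointwise does so uniformly on compact sets.

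\section{Amenable actions and asymptotic morphisms}\label{sec:prelim}

\subsection{The approximation property}
For a $G$-algebra $A$, the Hilbert module $L^2(G,A)$ is the completion of $C_c(G,A)$ for $\langle\xi,\zeta\rangle=\int\xi(h)^*\zeta(h)\,dh$. The algebra $A$ acts pointwise on both sides, and $(g\xi)(h)=g(\xi(g^{-1}h))$. The same notation applies to $L^2(G^n,A)$. By \cite[Theorems 2.13 and 3.2]{OS}, amenability of $A$ is equivalent to each of the following conditions.
\begin{itemize}
\item[(AP)] There is a bounded net $(\xi_i)$ in $L^2(G,A)$ with $\langle\xi_i,a(g\xi_i)\rangle\to a$ for all $a\in A$.
\item[(QAP)] There is a net $(\xi_i)$ in the unit ball of $L^2(G,A)$ such that $\langle\xi_i,\xi_i\rangle\to1$ strictly, $a\xi_i-\xi_ia\to0$ and $(g\xi_i-\xi_i)a\to0$ for all $a\in A$.
\end{itemize}
Since $\|a(g\xi_i)-(g\xi_i)a\|=\|g^{-1}(a)\xi_i-\xi_ig^{-1}(a)\|$, a net as in (QAP) satisfies
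\begin{equation}\label{eq:QAP}
a(g\xi_i)-\xi_ia\to0\qquad(a\in A).
\end{equation}
Tensoring such a net with an approximate unit of another $G$-algebra $D$ shows that $D\otimes A$ is amenable. Amenability also passes to extensions and inductive limits \cite[Proposition 3.7]{OS}.

\begin{lemma}\label{lem:unit}
Let $A$ be amenable, $S\sbe G$ compact, $\mathcal F\sbe A$ finite and $\eta>0$. There is $\xi$ in the algebraic tensor product $C_c(G)\odot\tilde A$ with $\langle\xi,\xi\rangle=1$ and $\|a(g\xi)-\xi a\|\le\eta$ for all $a\in\mathcal F$ and $g\in S$.
\end{lemma}
\begin{proof}
If $G$ is compact, take a scalar constant. Otherwise choose a net as in (QAP) inside $C_c(G)\odot A$, and unit vectors $k_i\in C_c(G)$ with $\supp k_i\cap\supp\xi_i=\emptyset$. The elements $d_i=(1-\langle\xi_i,\xi_i\rangle)^{1/2}$ satisfy $d_ia\to0$ and $a\,g(d_i)\to0$ for $a\in A$. By \eqref{eq:QAP}, the vector $\xi_i+k_i\otimes d_i$ works for large $i$.
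\end{proof}

\subsection{From asymptotic morphisms to Kasparov theory}

\begin{definition}
A \emph{completely positive equivariant asymptotic morphism}, or \emph{cp asymptotic morphism}, $\varphi\colon B\asto D$ between $G$-algebras is a point-norm continuous family $(\varphi_t)_{t\ge1}$ of cpc maps $B\to D$ such that, as $t\to\infty$,
\[
\varphi_t(bb')-\varphi_t(b)\varphi_t(b')\to0,\qquad \varphi_t(g(b))-g(\varphi_t(b))\to0\qquad(b,b'\in B).
\]
Two of them are \emph{equivalent} if their difference tends to zero pointwise.
\end{definition}

Without a group action such families define classes in $\KK$ \cite{HT}. In the equivariant case the maps $\varphi_t$ have no covariant Stinespring dilation, but amenability provides an approximate one.

\begin{proposition}\label{prop:class}
Let $B$ and $D$ be separable $G$-algebras with $B$ amenable. Every cp asymptotic morphism $\varphi\colon B\asto D$ has a class $[\varphi]\in\KK^G(B,D)$, with the following properties.
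\begin{enumerate}[(a)]
\item Equivalent cp asymptotic morphisms have the same class.
\item An equivariant $*$-homomorphism has its usual class.
\item If $i\colon B'\to B$ and $p\colon D\to D'$ are equivariant $*$-homomorphisms of separable $G$-algebras and $B'$ is amenable, then $[p\circ\varphi\circ i]=[p]\circ[\varphi]\circ[i]$.
\end{enumerate}
\end{proposition}
\begin{proof}
By a \emph{dilation} of $\varphi$ we mean a countably generated $G$-Hilbert $D$-module $\cE$, an equivariant $*$-homomorphism $\pi\colon B\to\bB(\cE)$, and a continuous path $(v_t)_{t\ge0}$ in the unit ball of $\cE$, with $v_0=0$, such that
\begin{equation}\label{eq:dilation}
\langle v_t,\pi(b)v_t\rangle-\varphi_t(b)\to0,\qquad\pi(b)(gv_t-v_t)\to0\qquad(b\in B).
\end{equation}

We first show that dilations exist. By separability there are $1=t_1<t_2<\cdots$, tending to infinity, such that the maps $\psi_k=\varphi_{t_k}$ satisfy $\sup_{t\in[t_k,t_{k+1}]}\|\varphi_t(b)-\psi_k(b)\|\to0$ for every $b$. For $\zeta,\zeta'\in C_c(G,B)$ put
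\[
\langle\zeta,\zeta'\rangle_k=\int_G(h\circ\psi_k\circ h^{-1})\big(\zeta(h)^*\zeta'(h)\big)\,dh\in D.
\]
A change of variable gives $\langle g\zeta,g\zeta'\rangle_k=g(\langle\zeta,\zeta'\rangle_k)$. Let $\cE_k$ be the Hausdorff completion of $C_c(G,B)\odot\tilde D$ for $\langle\zeta\otimes d,\zeta'\otimes d'\rangle=d^*\langle\zeta,\zeta'\rangle_kd'$. As in Stinespring's construction, complete positivity makes $\cE_k$ a separable $G$-Hilbert $D$-module on which $B$ acts equivariantly by left multiplication. Asymptotic equivariance gives
\[
\langle\zeta,\zeta'\rangle_k-\psi_k(\langle\zeta,\zeta'\rangle)\to0\qquad(k\to\infty).
\]
For fixed $b\in B$ and $\xi\in C_c(G,B)$, this holds for $\zeta=\zeta'=b(g\xi-\xi)$ uniformly for $g$ in compact sets. By (QAP) and \eqref{eq:QAP} there is a sequence $\xi_i\in C_c(G,B)$ with $\|\xi_i\|<1$, $\langle\xi_i,b\xi_i\rangle\to b$ and $b(g\xi_i-\xi_i)\to0$. Let $i(k)$ tend to infinity slowly enough, put $w_k=\xi_{i(k)}\otimes1\in\cE_k$, and replace finitely many $w_k$ by $0$. Then
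\[
\|w_k\|\le1,\qquad\langle w_k,bw_k\rangle-\psi_k(b)\to0,\qquad b(gw_k-w_k)\to0.
\]
In $\cE=\bigoplus_k\cE_k$ set $v_t=tw_1$ on $[0,1]$, and $v_t=\cos(s)w_k+\sin(s)w_{k+1}$ on $[t_k,t_{k+1}]$, where $s$ runs linearly from $0$ to $\pi/2$. This is a dilation.

Now take any dilation. Expanding the inner product and using $\|v_t\|\le1$, we get
\[
\|\pi(b)v_t-v_t\varphi_t(b)\|^2\le\|\varphi_t(b^*b)-\varphi_t(b)^*\varphi_t(b)\|+o(1)\to0.
\]
Let $P_t=\theta_{v_t,v_t}$. It follows that each of $\pi(b)P_t$, $P_t\pi(b)$ and $P_t\pi(b)P_t$ equals $\theta_{v_t\varphi_t(b),v_t}+o(1)$. Hence $[\pi(b),P_t]\to0$ and $\pi(b)(P_t^2-P_t)\to0$. Moreover,
\[
\pi(bb')(g(P_t)-P_t)=\pi(b)(\theta_{gv_t,gv_t}-\theta_{v_t,v_t})\pi(b')+o(1)\to0
\]
by \eqref{eq:dilation}. The path $P_t$ is continuous in $\bK(\cE)$ and starts at $0$. So $(C_0((0,\infty),\cE),\pi,2P-1)$ is an odd equivariant Kasparov cycle for the pair $(B,C_0((0,\infty),D))$. For $\chi(t)=\min\{t,1\}$, the cycle $(C_0(0,\infty),1,2\chi-1)$ is the invertible Bott class $\tau\in\KK_1(\C,C_0(0,\infty))$. We define $[\varphi]$ by requiring that $(\tau\otimes1_D)\circ[\varphi]$ be the class of our cycle.

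If $(\cE',\pi',v')$ is another dilation, then so is $(\cE\oplus\cE',\pi\oplus\pi',\cos(s)v\oplus\sin(s)v')$ for each $s\in[0,\pi/2]$. This is an operator homotopy between the two cycles, up to degenerate summands. Thus $[\varphi]$ is well defined, and (a) holds because equivalent families have the same dilations.

For (b), take $\cE=D$, $\pi=\varphi$ and a continuous approximate unit $(v_t)$. Then $t\mapsto\varphi(b)(v_t^2-\chi(t))$ lies in $C_0((0,\infty),D)$, so we may replace $P$ by $\chi$. For (c), note that $(\cE\otimes_pD',(\pi\circ i)\otimes1,v_t\otimes1)$ is a dilation of $p\circ\varphi\circ i$.
\end{proof}

\section{Almost equivariant predictions}\label{sec:entropy}

This section concerns only the group. Fix $\mu_0\in\Prob(G)$. For a nonempty compact set $F\sbe G$, let $Q(F)\sbe\Prob(G)$ be the closed convex hull of $\{g\mu_0:g\in F\}$. It is compact in norm.

We use two standard facts about the relative entropy $\Ent(\rho|\sigma)$ of probability measures on standard Borel spaces \cite{Gray}. One is Pinsker's inequality $\|\rho-\sigma\|^2\le2\Ent(\rho|\sigma)$. The other is the chain rule. For a probability measure $\rho$ on $G^K$, write $\rho_j(\omega)$ for the conditional law of the $j$-th coordinate, given that the later coordinates are $\omega_{j+1},\dots,\omega_K$. Then
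\[
\Ent(\rho|\sigma)=\sum_{j=1}^K\int\Ent\big(\rho_j(\omega)\,|\,\sigma_j(\omega)\big)\,d\rho(\omega).
\]
If $\rho\le c\sigma$, then $\Ent(\rho|\sigma)\le\log c$. Together with the Cauchy--Schwarz inequality, these facts give
\begin{equation}\label{eq:merging}
\rho\le c\sigma\quad\Longrightarrow\quad\frac1K\sum_{j=1}^K\int\|\rho_j(\omega)-\sigma_j(\omega)\|\,d\rho(\omega)\le\Big(\frac{2\log c}{K}\Big)^{1/2}.
\end{equation}
This quantitative form of the merging of opinions \cite{BD} goes back to Solomonoff \cite{Solomonoff}. What matters for us is that it does not depend on the supports of the measures.

\begin{proposition}\label{prop:predict}
For every compact $S\sbe G$ and $\eps>0$ there are an integer $K\ge1$ and a compact set $L\sbe G$ with the following property. Given any nonempty compact sets $F_1,\dots,F_K\sbe G$, there are continuous maps $\kappa_j\colon G^K\to Q(LF_j)$, for $j=1,\dots,K$, such that $\kappa_j(\omega)$ depends only on $\omega_{j+1},\dots,\omega_K$ and
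\[
\frac1K\sum_{j=1}^K\|\kappa_j(s\omega)-s\kappa_j(\omega)\|_1\le\eps\qquad(s\in S,\ \omega\in F_1\times\dots\times F_K).
\]
\end{proposition}
\begin{proof}
We may assume $e\in S$. Choose a compact neighbourhood $U$ of $e$ and put
\[
R=USU^{-1},\qquad L=U^{-1}RU,\qquad c_1=\max_{s\in S,\,t\in U}\frac{|R|}{|Ust^{-1}|},\qquad c_2=\frac{|RU|}{|U|}.
\]
Take $K$ so large that $\eps':=2(2\log c_2/K)^{1/2}<\eps/c_1$. For a compact set $T$ of positive measure, $m_T$ denotes the normalized restriction of Haar measure to $T$.

Let $F_1,\dots,F_K$ be given, with product $\Omega$. Call a tuple $\kappa=(\kappa_j)$ \emph{admissible} if each $\kappa_j\colon G^K\to Q(RUF_j)$ is continuous and depends only on the coordinates after the $j$-th. Define
\[
d_\kappa(r,\omega)=\frac1K\sum_j\|\kappa_j(r\omega)-r\kappa_j(\omega)\|_1,\qquad
\Delta_\kappa(\omega)=\iint d_\kappa(r,t\omega)\,dm_R(r)\,dm_U(t).
\]

\emph{Step 1: for every probability measure $\rho^0$ on $\Omega$ there is an admissible $\kappa$ with $\int\Delta_\kappa\,d\rho^0<\eps/c_1$.}
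Put $\rho=\int t\rho^0\,dm_U(t)$ and $\sigma=\int t\rho^0\,dm_{RU}(t)$. For $r\in R$ we have $r\rho\le c_2\sigma$, that is, $\rho\le c_2\,r^{-1}\sigma$. Choose Borel versions of the conditional laws $\sigma_j(\omega)$ that are supported in $RUF_j$ for every $\omega$. The conditional laws of $r^{-1}\sigma$ are $r^{-1}\sigma_j(r\omega)$. Applying \eqref{eq:merging} to $r^{-1}\sigma$ and to $\sigma$, we obtain
\[
\frac1K\sum_j\int\|r^{-1}\sigma_j(r\omega)-\sigma_j(\omega)\|\,d\rho(\omega)\le\eps'\qquad(r\in R).
\]
The Borel maps $\kappa_j(\omega)=\int g\mu_0\,d\sigma_j(\omega)(g)\in Q(RUF_j)$ therefore satisfy $\int d_\kappa(r,\omega)\,d\rho(\omega)\le\eps'$ for all $r\in R$.

Each $\kappa_j$ can be approximated in $L^1(\sigma)$ by continuous maps of the same variables into the same compact convex set. Indeed, approximate it by a map with finitely many values, and then replace the indicator functions by a partition of unity. Since $\rho$ and $r\rho$ are dominated by $c_2\sigma$, we get an admissible $\kappa$ with $\sup_{r\in R}\int d_\kappa(r,\omega)\,d\rho(\omega)<\eps/c_1$. Integrating over $r$ proves Step 1.

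\emph{Step 2: there is an admissible $\kappa$ with $\Delta_\kappa<\eps/c_1$ on all of $\Omega$.}
The admissible tuples form a convex set, and $\Delta_\kappa$ is convex in $\kappa$. So the functions in $C(\Omega,\R)$ that dominate some $\Delta_\kappa$ form a convex set. Suppose it were disjoint from the open convex set $\{h:\max h<\eps/c_1\}$. A separating functional is bounded above on the latter set, so it is positive. After normalization it is a probability measure $\rho^0$ with $\int\Delta_\kappa\,d\rho^0\ge\eps/c_1$ for all admissible $\kappa$. This contradicts Step 1.

\emph{Step 3: smoothing.}
With $\kappa$ as in Step 2, put $\kappa'_j(\omega)=\int t^{-1}\kappa_j(t\omega)\,dm_U(t)\in Q(LF_j)$. Let $s\in S$ and $\omega\in\Omega$. For $t,t'\in U$ and $r=t'st^{-1}$ we have
\[
\|(t's)^{-1}\kappa_j(t's\omega)-t^{-1}\kappa_j(t\omega)\|_1=\|\kappa_j(rt\omega)-r\kappa_j(t\omega)\|_1.
\]
If $t'$ has law $m_U$, then $r$ has law $m_{Ust^{-1}}\le c_1m_R$. Hence
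\[
d_{\kappa'}(s,\omega)\le\iint d_\kappa(t'st^{-1},t\omega)\,dm_U(t')\,dm_U(t)\le c_1\Delta_\kappa(\omega)<\eps,
\]
and $\kappa'$ is the required tuple.
\end{proof}

\section{A multiplicative Reiter condition}\label{sec:reiter}

\subsection{From affine functions to operator valued functions}
Let $A$ and $D$ be C$^*$-algebras, $X$ a finite power of $G$, and $V\in L^2(X,\tilde A)$ a vector with $\langle V,V\rangle=1$. We view $V$ in $L^2(X,\tilde D\otimes\tilde A)$. The projection $P=\theta_{V,V}$ acts on this module, and so do the bounded continuous functions $X\to\tilde D\otimes\tilde A$, by left multiplication. Constant functions with values in $D=D\otimes1$ commute with $P$. For scalar $h$, the norm of $[P,h]$ does not depend on $D$.

For a map $f\colon\Prob(G)\to D$ we write $o_f(\eps)=\sup\{\|f(\mu)-f(\mu')\|:\|\mu-\mu'\|_1\le\eps\}$.

\begin{lemma}\label{lem:affine}
To every compact convex set $Q\sbe\Prob(G)$ and every $\eps>0$ one can assign $\delta(Q,\eps)>0$ so that the following holds for all $X$ and $P$ as above. Let $\nu=\sum_n\lambda_n\nu_n$ be a finite convex combination of continuous maps $\nu_n\colon X\to Q_n$ into compact convex subsets of $\Prob(G)$, and let $\eps_n>0$ with $\sum_n\eps_n\le\eps$. Suppose that
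\[
\|[P,\ell\circ\nu_n]\|\le\delta(Q_n,\eps_n)
\]
for all $n$ and all continuous affine $\ell\colon Q_n\to[-1,1]$. Then, for every C$^*$-algebra $D$ and every bounded uniformly continuous $f\colon\Prob(G)\to D$,
\[
\|[P,f\circ\nu]\|\le2\eps\|f\|+2o_f(\eps).
\]
\end{lemma}
\begin{proof}
Given $(Q,\eps)$, choose finitely many points $y_k\in Q$ and functions $\chi_k\in C(Q)_+$ such that $\sum_k\chi_k^2=1$ and $\chi_k$ vanishes outside the $\eps$-ball around $y_k$. By the Stone--Weierstrass theorem, each $\chi_k$ is a uniform limit of polynomials in continuous affine functions $\ell\colon Q\to[-1,1]$. So there is $\delta(Q,\eps)>0$ such that, for any $X$ and $P$ and any continuous $\mu\colon X\to Q$, the bounds $\|[P,\ell\circ\mu]\|\le\delta(Q,\eps)$ for all such $\ell$ imply $\sum_k\|[P,\chi_k\circ\mu]\|\le\eps$.

Let $y_{n,k}$ and $\chi_{n,k}$ be the data chosen for $(Q_n,\eps_n)$. The column $W_n=(\chi_{n,k}\circ\nu_n)_k$ is an isometry with $\|W_nP-(P\otimes1)W_n\|\le\eps_n$. Let $W$ be the column with entries $\prod_n\chi_{n,k_n}\circ\nu_n$, indexed by the multi-indices $(k_n)_n$. It is a product of amplifications of the $W_n$, so it is an isometry and $\|WP-(P\otimes1)W\|\le\eps$.

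Let $\Lambda$ be the diagonal matrix with entries $f(\sum_n\lambda_ny_{n,k_n})\in D$. It commutes with $P\otimes1$, hence $\|[P,W^*\Lambda W]\|\le2\eps\|f\|$. The operator $W^*\Lambda W$ is multiplication by a function whose value at $x$ is a convex combination of values of $f$ at points within $\eps$ of $\nu(x)$. Thus $\|W^*\Lambda W-f\circ\nu\|\le o_f(\eps)$, and the lemma follows.
\end{proof}

\subsection{A forest of approximating vectors}\label{ssec:forest}
Let $A$ be a separable amenable $G$-algebra. Fix a dense sequence $(a_i)$ in $A$ and compact sets $e\in S_1\sbe S_2\sbe\cdots$ whose interiors cover $G$. Let $K_m$ and $L_m$ be given by Proposition~\ref{prop:predict} for $S_m$ and $\eps=1/m$.

We will choose vectors $\xi_1,\xi_2,\ldots\in C_c(G)\odot\tilde A$ with $\langle\xi_n,\xi_n\rangle=1$. For an interval of integers $I=\{i,\dots,j\}$ put
\[
V_I(\omega)=\xi_i(\omega_i)\xi_{i+1}(\omega_{i+1})\cdots\xi_j(\omega_j)\qquad(\omega\in G^I),
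\]
with $V_\emptyset=1$. If $\zeta_1,\zeta_2$ are functions of one set of variables and $\zeta_1',\zeta_2'$ are functions of a disjoint set, then
\begin{equation}\label{eq:product}
\langle\zeta_1\zeta_1',\zeta_2\zeta_2'\rangle=\langle\zeta_1',\langle\zeta_1,\zeta_2\rangle\zeta_2'\rangle,\qquad\|\zeta_1\zeta_1'\|\le\|\zeta_1\|\,\|\zeta_1'\|.
\end{equation}
In particular $\langle V_I,V_I\rangle=1$. For every C$^*$-algebra $D$ we get a cpc map
\[
E_I\colon C_b(G^I,D\otimes\tilde A)\to D\otimes\tilde A,\qquad E_I(h)=\langle V_I,hV_I\rangle.
\]

While choosing the vectors, we divide the positive integers into consecutive finite intervals $T_1,T_2,\dots$ and make each $T_m$ a rooted tree. We first describe the choices made at a new vertex $n$ of $T_m$, assuming that the vectors $\xi_i$ and numbers $\delta_i>0$ have been chosen for $i<n$.

Put $\eta_n=2^{-n}\min\{1,\delta_1,\dots,\delta_{n-1}\}$. Since each $V_I$ is an algebraic tensor, there is a finite dimensional subspace $\cW_n\sbe\tilde A$ such that
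\[
E_I(h\otimes a)\in D\otimes\cW_n
\]
for all $D$, all intervals $I\sbe\{1,\dots,n-1\}$, all $h\in C_b(G^I,D)$ and all $a\in\{1,a_1,\dots,a_n\}$. By Lemma~\ref{lem:unit} we can choose $\xi_n$ such that
\begin{align}
\|a_i(g\xi_n)-\xi_na_i\|&\le\eta_n&&(i\le n,\ g\in S_n),\label{eq:choice1}\\
\|x\xi_n-\xi_nx\|&\le\eta_n\|x\|&&(x\in D\otimes\cW_n,\ D\text{ arbitrary}).\label{eq:choice2}
\end{align}
For \eqref{eq:choice2} it is enough that $\xi_n$ nearly commute with a basis of $\cW_n$, because the coefficients of $x$ in this basis are given by slice maps, whose norms are bounded independently of $D$. Finally, put
\[
F_n=\supp\xi_n,\qquad Q_n=Q(L_mF_n),\qquad\delta_n=\delta(Q_n,2^{-n}),
\]
and choose an integer $M_n$ with $M_n^{-1/2}\le\delta_n/2$.

To \emph{grow a tree of height $k$} means the following. Take the least unused integer $n$ as the root and make the choices above. If $k>1$, then grow $M_n$ trees of height $k-1$, one after the other, and declare their roots to be the children of $n$. By induction on $k$, this takes finitely many steps. We grow $T_1$ with height $K_1$, then $T_2$ with height $K_2$, and so on. A vertex $c$ and its descendants form an interval, which we call $I_c$. Note that $\min T_m\ge m$.

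By \eqref{eq:product}, \eqref{eq:choice1} and telescoping, $\|a_i(gV_I)-V_Ia_i\|\le2^{1-n}$ whenever $i\le n\le\min I$ and $g\in S_n$. Hence
\begin{equation}\label{eq:Vcentral}
a(gV_I)-V_Ia\to0\quad\text{as }\min I\to\infty,
\end{equation}
uniformly for $a$ in compact subsets of $A$.

\subsection{Concentration of the predictions}
Fix $m$ and write $K=K_m$. For each branch $b=(n_1,\dots,n_K)$ of $T_m$, running from the root to a leaf, apply Proposition~\ref{prop:predict} to $F_{n_1},\dots,F_{n_K}$. We regard the resulting maps as maps $\kappa^b_j\colon G^{T_m}\to Q_{n_j}$ that depend only on the coordinates $n_{j+1},\dots,n_K$. Choose $b$ at random by starting at the root and always passing to a uniformly distributed child. With $\mathbb P$ and $\mathbb E$ denoting probability and expectation for this finite random choice, put
\[
\bar\nu_m=\frac1K\sum_{j=1}^K\mathbb E[\kappa^b_j]\colon G^{T_m}\to\Prob(G).
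\]
Averaging the estimate of Proposition~\ref{prop:predict} over the branches gives
\begin{equation}\label{eq:nuequivariant}
\|\bar\nu_m(s\omega)-s\bar\nu_m(\omega)\|_1\le1/m\qquad\Big(s\in S_m,\ \omega\in\prod_{n\in T_m}F_n\Big).
\end{equation}

For a vertex $n$ that occupies the $j$-th place in the branches through it, let $\lambda_n=\mathbb P(n\in b)/K$ and $\nu_n=\mathbb E[\kappa^b_j\mid n\in b]$. Then $\nu_n$ takes values in $Q_n$, and $\bar\nu_m=\sum_{n\in T_m}\lambda_n\nu_n$ is a convex combination. If $n$ is a leaf, $\nu_n$ is constant. Otherwise
\begin{equation}\label{eq:children}
\nu_n=\frac1{M_n}\sum_{c\text{ child of }n}\nu_{n,c},\qquad\nu_{n,c}=\mathbb E[\kappa^b_j\mid c\in b],
\end{equation}
where $\nu_{n,c}$ takes values in $Q_n$ and depends only on the coordinates in $I_c$.

\begin{lemma}\label{lem:concentration}
Let $J$ be a finite interval containing $T_m$, and let $P=\theta_{V_J,V_J}$. Then $\|[P,\ell\circ\nu_n]\|\le\delta_n$ for every $n\in T_m$ and every continuous affine $\ell\colon Q_n\to[-1,1]$.
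\end{lemma}
\begin{proof}
We may assume that $n$ is not a leaf. For each child $c$ of $n$ put
\[
h_c=\ell\circ\nu_{n,c},\qquad x_c=E_{I_c}(h_c)\in\tilde A,\qquad\zeta_c=h_cV_{I_c}-V_{I_c}x_c.
\]
The vector $\zeta_c$ is the component of $h_cV_{I_c}$ orthogonal to $V_{I_c}$. So $\|\zeta_c\|\le1$ and $\langle\zeta_c,V_{I_c}\rangle=0$. Let $J_c^-$ and $J_c^+$ be the parts of $J$ before and after $I_c$, and let $Z_c=V_{J_c^-}\zeta_cV_{J_c^+}$. Then
\[
h_cV_J=Z_c+V_{J_c^-}V_{I_c}\,x_c\,V_{J_c^+}.
\]
The contraction $x_c$ belongs to $\cW_i$ for all $i\in J_c^+$. By \eqref{eq:choice2},
\[
\|h_cV_J-Z_c-V_Jx_c\|\le\sum_{i>n}\eta_i\le\delta_n/2.
\]
If $c<c'$ are children of $n$, then $Z_{c'}=V_{J_c^-}V_{I_c}Z'$ for a function $Z'$ of the coordinates in $J_c^+$. By \eqref{eq:product},
\[
\langle Z_c,Z_{c'}\rangle=\big\langle V_{J_c^+},\langle\zeta_c,V_{I_c}\rangle Z'\big\rangle=0.
\]
Therefore $\|\sum_cZ_c\|\le M_n^{1/2}$. Since $(1-P)V_Jx_c=0$, formula \eqref{eq:children} yields
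\[
\|(1-P)(\ell\circ\nu_n)V_J\|\le M_n^{-1/2}+\delta_n/2\le\delta_n.
\]
As $\ell\circ\nu_n$ is self-adjoint, the left side equals $\|[P,\ell\circ\nu_n]\|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Naturality in the statement means that $(p\otimes\id)\circ\Phi^D_t=\Phi^{D'}_t\circ(p_*\otimes\id)$ for every equivariant $*$-homomorphism $p\colon D\to D'$, where $p_*(f)=p\circ f$.

\begin{proof}[Proof that (a) implies (b)]
We keep the notation above. Let $J_m=T_m\cup T_{m+1}$. For $t\in[m,m+1]$ put
\[
\bar\nu_t=(m+1-t)\bar\nu_m+(t-m)\bar\nu_{m+1}\colon G^{J_m}\to\Prob(G).
\]
Regarding $x\in\UC(D)\otimes A$ as a map $\Prob(G)\to D\otimes A$, define
\[
\Psi_{m,t}(x)=E_{J_m}(x\circ\bar\nu_t)\in D\otimes A.
\]
These maps are cpc, natural in $D$, and point-norm continuous in $t\in[m,m+1]$. We study them as $m\to\infty$. All estimates are uniform in $t$, and it suffices to check them on elementary tensors. Write $V=V_{J_m}$ and $P=\theta_{V,V}$.

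\emph{Constants.} For $d\in D^G$ we have $\Psi_{m,t}(d\otimes a)=d\otimes\langle V,aV\rangle\to d\otimes a$ by \eqref{eq:Vcentral}.

\emph{Multiplicativity.} The map $\bar\nu_t$ is a convex combination of the $\nu_n$ with $n\in J_m$, and $\sum_{n\in J_m}2^{-n}\le2^{1-m}$. For $f\in\UC(D)$, Lemmas~\ref{lem:affine} and~\ref{lem:concentration} give
\[
\|[P,f\circ\bar\nu_t]\|\le2^{2-m}\|f\|+2o_f(2^{1-m})\to0.
\]
For $y=f\otimes a$ it follows that
\[
\|(1-P)(y\circ\bar\nu_t)V\|\le\|f\|\,\|aV-Va\|+\|[P,f\circ\bar\nu_t]\|\,\|a\|\to0.
\]
Consequently,
\[
\Psi_{m,t}(xy)-\Psi_{m,t}(x)\Psi_{m,t}(y)=\big\langle V,(x\circ\bar\nu_t)(1-P)(y\circ\bar\nu_t)V\big\rangle\to0.
\]

\emph{Equivariance.} Write $a=b^*c$ with $b,c\in A$, so that $\Psi_{m,t}(f\otimes a)=\langle bV,(f\circ\bar\nu_t)cV\rangle$. Since $f$ is equivariant,
\[
g(\Psi_{m,t}(f\otimes a))=\big\langle g(b)(gV),\,f_g\,g(c)(gV)\big\rangle,\qquad f_g(\omega)=f\big(g\bar\nu_t(g^{-1}\omega)\big).
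\]
By \eqref{eq:Vcentral} we may replace both occurrences of $gV$ by $V$, with an error that tends to zero. The vector $V$ is supported in $\prod_{n\in J_m}F_n$. On this set $\|f_g-f\circ\bar\nu_t\|\le o_f(1/m)$ as soon as $g^{-1}\in S_m$, by \eqref{eq:nuequivariant}. Hence $g(\Psi_{m,t}(f\otimes a))-\Psi_{m,t}(f\otimes g(a))\to0$.

\emph{Matching the endpoints.} Put $x_m=E_{T_m}((f\circ\bar\nu_m)\otimes a_i)$. By \eqref{eq:product},
\begin{align*}
\Psi_{m-1,m}(f\otimes a_i)&=E_{T_m}\big((f\circ\bar\nu_m)\otimes\langle V_{T_{m-1}},a_iV_{T_{m-1}}\rangle\big),\\
\Psi_{m,m}(f\otimes a_i)&=\langle V_{T_{m+1}},x_mV_{T_{m+1}}\rangle.
\end{align*}
The first expression is $x_m+o(1)$ by \eqref{eq:Vcentral}. So is the second, by \eqref{eq:choice2}, because $x_m\in D\otimes\cW_n$ for all $n\in T_{m+1}$ once $m\ge i$. Thus $\Psi_{m-1,m}-\Psi_{m,m}\to0$ pointwise.

Concatenate the paths $(\Psi_{m,t})_{t\in[m,m+1]}$, inserting between consecutive ones the line segment from $\Psi_{m-1,m}$ to $\Psi_{m,m}$. The resulting path $\Phi^D$ has all the required properties.
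\end{proof}

\begin{proof}[Proof that (b) implies (a)]
Let $D$ be the unitization of $\bK(\C\oplus L^2(G))$, and let $q\in D^G$ be the projection onto $\C$. Put $f(\mu)=\theta_{\sqrt\mu,1}$. Since
\begin{equation}\label{eq:sqrt}
\|\sqrt\mu-\sqrt{\mu'}\|_2^2\le\|\mu-\mu'\|_1,
\end{equation}
we have $f\in\UC(D)$. Also $f=(1-q)fq$ and $f^*f=q$. For a positive contraction $u\in A$, the corner $\xi_t=(1-q)\Phi^D_t(f\otimes u)q$ is an element of the unit ball of $L^2(G,A)$. Factoring $f\otimes u=((1-q)\otimes u^{1/3})(f\otimes u^{1/3})(q\otimes u^{1/3})$ shows that $\xi_t-\Phi^D_t(f\otimes u)\to0$. Asymptotic multiplicativity and equivariance now give $\langle\xi_t,a(g\xi_t)\rangle\to ua\,g(u)$. Letting $u$ run through an approximate unit, we obtain (AP).
\end{proof}

\section{Bott periodicity and the Baum--Connes conjecture}\label{sec:BC}

We use the following facts from \cite{MN}. The category $\KK^G$ of separable $G$-algebras is triangulated. Its localising subcategories are the triangulated subcategories closed under countable direct sums, and they are closed under retracts. Proper $G$-algebras belong to $\CI$. The assembly map is an isomorphism for coefficients in $\CI$.

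\subsection{The algebra of a Hilbert space}
Let $\cH$ be the real Hilbert space $L^2(G,\ell^2_\R)$, on which $G$ acts linearly by left translation. We recall the algebra $\cA(\cH)$ from \cite{HKT,HK}. Let $\cS=C_0(\R)$, graded by parity, and let $\mathsf X$ be the identity function on $\R$. For a finite dimensional subspace $\cV\sbe\cH$ put $\cA(\cV)=\cS\mathbin{\hat\otimes}C_0(\cV,\operatorname{Cliff}(\cV))$. Each $v\in\cV$ gives a $*$-homomorphism
\[
\beta_v\colon\cS\to\cA(\cV),\qquad\beta_v(f)=f(\mathsf X\mathbin{\hat\otimes}1+1\mathbin{\hat\otimes}C_v),\qquad C_v(x)=x-v\in\operatorname{Cliff}(\cV).
\]
For $\cV\sbe\cV'$, applying the map $\beta_0$ of $\cV'\ominus\cV$ to the factor $\cS$ embeds $\cA(\cV)$ in $\cA(\cV')$, compatibly with the maps $\beta_v$. The inductive limit $\cA(\cH)$ is a separable nuclear $G$-algebra. (One may also build the algebra on the doubled spaces $\cV\times\cV$. This makes no difference here, because $\cH\cong\cH\oplus\cH$.) From now on we forget all gradings.

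We thus have maps $\beta_v\colon\cS\to\cA(\cH)$ for all $v\in\cH$, with $g\circ\beta_v=\beta_{gv}$. The resolvent identity gives $\|\beta_v(f)-\beta_w(f)\|\le\|v-w\|$ for $f(x)=(x\pm i)^{-1}$. These two functions generate $\cS$, so
\begin{equation}\label{eq:bottuc}
v\mapsto\beta_v(f)\text{ is uniformly continuous for every }f\in\cS.
\end{equation}

Let $Z=\{(x,r)\in\cH\times\R:\|x\|^2\le r\}$, where $\cH$ carries the weak topology. This is a second countable locally compact $G$-space. The center of $\cA(\cV)$ contains $C_0([0,\infty)\times\cV)$, as the scalar functions that are even in the first variable. We pull these functions back to $Z$ along $(x,r)\mapsto((r-\|p_\cV x\|^2)^{1/2},p_\cV x)$, where $p_\cV$ is the orthogonal projection. This is compatible with the connecting maps, and in the limit it embeds $C_0(Z)$ equivariantly and nondegenerately in the center of $\cA(\cH)$. For even $f$, the element $\beta_v(f)$ is the function
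\begin{equation}\label{eq:center}
(x,r)\mapsto f\big((r-2\langle x,v\rangle+\|v\|^2)^{1/2}\big).
\end{equation}

The next theorem is the case of a linear action of a result that holds for every affine isometric action, proper or not. See \cite[Chapter 7]{Nishikawa} for a detailed account.

\begin{theorem}[{Higson--Kasparov \cite[Section 6]{HK}}]\label{thm:HK}
The class of $\beta_0$ in the equivariant E-theory group $E_G(\cS,\cA(\cH))$ has a left inverse.
\end{theorem}

In \cite{HK} the Bott class is defined by the family $f\mapsto\beta_0(f(\cdot/t))$. For a linear action this is equivariantly homotopic to $\beta_0$.

\begin{corollary}\label{cor:leftinverse}
If $A$ is separable and amenable, then $\beta_0\otimes\id_A$ has a left inverse in $\KK^G$.
\end{corollary}
\begin{proof}
Let $\cR=C_0(\R)\otimes\bK(L^2(G)\otimes\ell^2)$. By the definition of $E_G$ \cite{GHT}, Theorem~\ref{thm:HK} provides equivariant asymptotic morphisms
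\[
\psi\colon\cR\otimes\cA(\cH)\asto\cR\otimes\cS,\qquad h\colon\cR\otimes\cS\asto C([0,1],\cR\otimes\cS)
\]
such that $\ev_0\circ h$ is equivalent to $\psi\circ(\id\otimes\beta_0)$ and $\ev_1\circ h$ to the identity. The domains are separable and nuclear, so by the Choi--Effros lifting theorem we may take $\psi_t$ and $h_t$ to be cpc. Then $\psi\otimes\id_A$ and $h\otimes\id_A$ are cp asymptotic morphisms with amenable domains. Proposition~\ref{prop:class} gives
\[
[\psi\otimes\id_A]\circ[\id_\cR\otimes\beta_0\otimes\id_A]=[\ev_0]\circ[h\otimes\id_A]=[\ev_1]\circ[h\otimes\id_A]=1.
\]
The claim follows because tensoring with $\cR$ is an autoequivalence of $\KK^G$.
\end{proof}

\subsection{The ideal away from the origin}
Let $Y=\{(x,r)\in Z:x\ne0\}$, an open invariant subset of $Z$, and let $\cJ=C_0(Y)\cA(\cH)$ be the corresponding ideal.

\begin{lemma}\label{lem:ideal}
The action of $G$ on $Y$ is topologically amenable. Consequently $\cJ\otimes A\in\CI$ for every separable $G$-algebra $A$.
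\end{lemma}
\begin{proof}
Let $(e_n)$ be an approximate unit for the compact operators on the complexification $\cH_\C$ with $\|g(e_n)-e_n\|\to0$ \cite[Lemma 2.12]{OS}. For $y\in\cH_\C$, let $|y|^2\in L^1(G)$ be the function $h\mapsto\|y(h)\|^2$. Define
\[
\mu_n\colon Y\to\Prob(G),\qquad\mu_n(x,r)=\frac{|e_nx|^2+n^{-1}\mu_0}{\|e_nx\|^2+n^{-1}}\qquad(n\ge1).
\]
These maps are continuous, because compact operators are weak-to-norm continuous on bounded sets.

Let $C\sbe Y$ be compact. There are $c>0$ and unit vectors $y_1,\dots,y_k$ with $\max_i|\langle x,y_i\rangle|\ge2c$ on $C$. Since $e_ny_i\to y_i$ and $x$ is bounded on $C$, we have $\|e_nx\|\ge c$ on $C$ for large $n$. Also $\|e_ngx-ge_nx\|\to0$ uniformly on $C$. The map $y\mapsto|y|^2/\|y\|^2$ is equivariant, and uniformly continuous on $\{\|y\|\ge c/2\}$. Hence $\|\mu_n(gz)-g\mu_n(z)\|_1\to0$ uniformly for $z\in C$. This proves amenability.

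By Tu's theorem for amenable groupoids \cite[Th\'eor\`eme 9.3]{Tu}, $C_0(Y)$ is a retract in $\KK^{G\ltimes Y}$ of a proper $G\ltimes Y$-algebra. Tensor over $Y$ with $\cJ\otimes A$ and then forget $Y$. This exhibits $\cJ\otimes A$ as a retract in $\KK^G$ of a proper $G$-algebra.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Theorem~\ref{thm:B} allows us to move the Bott element from the origin to the unit sphere of $\cH$, where it lies in $\cJ$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $A$ be separable and amenable. An increasing homeomorphism $(-1,1)\to\R$ induces a $*$-homomorphism $\varrho\colon\cS\to C_0(-1,1)\sbe\cS$ that is homotopic to the identity. If $\|v\|=1$ and $f\in C_0(-1,1)$ is even, then the function \eqref{eq:center} vanishes wherever $x=0$, so $\beta_v(f)\in\cJ$. The even functions contain an approximate unit of $C_0(-1,1)$. Therefore $\beta_v(\varrho(\cS))\sbe\cJ$ for every unit vector $v$.

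Fix a unit vector $w\in\ell^2_\R$. The map $u(\mu)=\sqrt\mu\,w$ from $\Prob(G)$ to the unit sphere of $\cH$ is equivariant, and it is uniformly continuous by \eqref{eq:sqrt}. Consider the separable $G$-algebra
\[
D=\{d\in C([0,1],\cA(\cH)):d(1)\in\cJ\}.
\]
By \eqref{eq:bottuc} there is a $*$-homomorphism
\[
\Theta\colon\cS\to\UC(D),\qquad\Theta(f)(\mu)(s)=\beta_{su(\mu)}(\varrho(f)).
\]
Theorem~\ref{thm:B} gives a cp asymptotic morphism $\varphi=\Phi^D\circ(\Theta\otimes\id_A)\colon\cS\otimes A\asto D\otimes A$. Its domain is amenable, so it has a class $[\varphi]$ by Proposition~\ref{prop:class}.

The map $\ev_0\circ\Theta(f)$ is constant, with the invariant value $\beta_0(\varrho(f))$. By naturality of $\Phi$, the family $(\ev_0\otimes\id_A)\circ\varphi$ is equivalent to $(\beta_0\circ\varrho)\otimes\id_A$. On the other hand, $\ev_0\colon D\to\cA(\cH)$ is equivariantly homotopic to $\iota\circ\ev_1$, where $\iota\colon\cJ\to\cA(\cH)$ is the inclusion. Hence
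\[
[\beta_0\otimes\id_A]=[\ev_0\otimes\id_A]\circ[\varphi]=[\iota\otimes\id_A]\circ[\ev_1\otimes\id_A]\circ[\varphi].
\]
The left side has a left inverse by Corollary~\ref{cor:leftinverse}. So the identity of $\cS\otimes A$ factors in $\KK^G$ through $\cJ\otimes A$. By Lemma~\ref{lem:ideal}, the suspension $\cS\otimes A$ belongs to $\CI$, and therefore so does $A$.

For the converse, consider the class of objects of $\KK^G$ that are isomorphic to an amenable $G$-algebra. It contains the compactly induced algebras, since these are proper. It is closed under suspensions and countable direct sums. Let $A$ and $B$ be amenable and put $\bK_G=\bK(L^2(G)\otimes\ell^2)$. By \cite{Thomsen}, every element of $\KK^G_1(A,B)$ is the class of an extension
\[
0\to B\otimes\bK_G\to C\to A\otimes\bK_G\to0
\]
with an equivariant cpc section. Such an extension gives an exact triangle \cite[Section 2.3]{MN}, and $C$ is amenable. Thus our class is also closed under mapping cones. It is therefore localising, and contains $\CI$.
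\end{proof}

Let $\underline EG$ be a second countable locally compact universal proper $G$-space.

\begin{corollary}\label{cor:consequences}
Let $A$ and $B$ be separable $G$-algebras with $A$ amenable.
\begin{enumerate}[(a)]
\item The assembly map with coefficients in $A\otimes B$ is an isomorphism.
\item The canonical map $\KK^G(A,B)\to\mathrm{RKK}^G(\underline EG;A,B)$ is an isomorphism.
\item If $B$ is amenable too, then an element of $\KK^G(A,B)$ is invertible as soon as its restriction to every compact subgroup is invertible.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) holds because $A\otimes B$ is amenable. By \cite[Sections 4 and 7]{MN}, part (b) holds whenever $A\in\CI$, and part (c) holds whenever $A,B\in\CI$.
\end{proof}

\section{Fell bundles and Green twisted actions}\label{sec:Fell}

From now on $G$ is countable and discrete. The separable C$^*$-algebras satisfying the UCT form a localising subcategory of $\KK$, which contains those of type~I.

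\begin{proposition}\label{prop:UCT}
Let $A$ be a separable amenable $G$-algebra. If $A\rtimes F$ satisfies the UCT for every finite subgroup $F$, then so does $A\rtimes_\red G$.
\end{proposition}
\begin{proof}
The source $\mathsf P$ of the Dirac morphism of $G$ lies in the localising subcategory generated by the algebras $C_0(G/F)$ with $F$ finite \cite[Section 9]{MN}. Since $A\in\CI$, the Dirac morphism gives $\mathsf P\otimes A\cong A$ in $\KK^G$. So $A\rtimes_\red G$ lies in the localising subcategory of $\KK$ generated by the algebras $C_0(G/F,A)\rtimes_\red G$. These are Morita equivalent to $A\rtimes F$.
\end{proof}

For a Fell bundle $\cB=\{B_t\}_{t\in G}$ and a subgroup $H$, write $\cB_H=\{B_t\}_{t\in H}$. The next result contains Theorem~\ref{thm:C}(a).

\begin{theorem}\label{thm:Fell}
Let $\cB$ be a separable Fell bundle over $G$ with the AP. Then $C^*(\cB)=C^*_\red(\cB)$ satisfies the UCT in each of the following cases.
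\begin{enumerate}[(a)]
\item $\cB$ is saturated and $C^*(\cB_F)$ satisfies the UCT for every finite subgroup $F$.
\item $B_e$ is of type~I.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $A$ be the C$^*$-algebra of kernels of $\cB$ \cite{Abadie}. It is the completion of the finitely supported matrices $(k(r,s))_{r,s\in G}$ with $k(r,s)\in B_{rs^{-1}}$, and $G$ acts by $t(k)(r,s)=k(rt,st)$. This action is amenable because $\cB$ has the AP \cite{ABF}; see also \cite[Section 4]{BF}. Let $p_r$ be the diagonal projection at $r$ in the multiplier algebra of $A$. Then $t(p_e)=p_{t^{-1}}$ and $p_eA\,t(p_e)=B_t$, which identifies $p_e(A\rtimes_\red H)p_e$ with $C^*_\red(\cB_H)$ for every subgroup $H$. For $H=G$ this corner is full. By Proposition~\ref{prop:UCT} it suffices to prove the UCT for $A\rtimes F$ with $F$ finite.

In case (a), the projection $p_e$ is already full in $A$, so $A\rtimes F$ is Morita equivalent to $C^*(\cB_F)$. In case (b), the corners $p_rAp_r\cong B_e$ generate $A$ as an ideal, so $A$ is of type~I. Hence so is $A\rtimes F$, which embeds in a matrix algebra over $A$.
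\end{proof}

\begin{corollary}
Let $\cB$ be a separable saturated Fell bundle over a countable torsion-free group. If $C^*_\red(\cB)$ is nuclear and $B_e$ satisfies the UCT, then $C^*_\red(\cB)$ satisfies the UCT.
\end{corollary}
\begin{proof}
Nuclearity of $C^*_\red(\cB)$ implies the AP \cite{ABF}.
\end{proof}

In particular, no counterexample to the UCT problem for nuclear C$^*$-algebras is a reduced crossed product, twisted or not, of a UCT algebra by a torsion-free group. Theorem~\ref{thm:Fell} also applies to the quotient bundles and Green twisted actions studied in \cite{BF}. Here nothing is required of the normal subgroup beyond the UCT for the new unit fiber.

\begin{corollary}
Let $N$ be a normal subgroup of $G$ such that $G/N$ is torsion-free.
\begin{enumerate}[(a)]
\item Let $\cB$ be a separable saturated Fell bundle over $G$ whose quotient bundle $\dot\cB$ over $G/N$ has the AP. If $C^*(\cB_N)$ satisfies the UCT, then so does $C^*(\cB)$.
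\item Let $(B,G,N,\alpha,\tau)$ be a Green twisted action on a separable C$^*$-algebra such that $G/N$ acts amenably on the center of the von Neumann algebra $B^{**}$. If $B$ satisfies the UCT, then so does $B\rtimes_{\alpha,\tau}G$.
\end{enumerate}
\end{corollary}
\begin{proof}
By \cite[Proposition 5.1]{BF}, the saturated bundle $\dot\cB$ has unit fiber $C^*(\cB_N)$ and cross-sectional algebra $C^*(\cB)$. By \cite[Section 6]{BF}, the algebra in (b) is the cross-sectional algebra of a saturated bundle over $G/N$ with unit fiber $B$, and this bundle has the AP. In both cases Theorem~\ref{thm:Fell}(a) applies.
\end{proof}

\section{Amenable actions on Kirchberg algebras}\label{sec:Kirchberg}

Gabe and Szab\'o \cite{GS} proved that two amenable, pointwise outer actions of a countable group on stable Kirchberg algebras are cocycle conjugate if and only if they are $\KK^G$-equivalent. With Corollary~\ref{cor:consequences} in place of the Higson--Kasparov theorem, we can follow the approach of Meyer \cite{Meyer} for amenable groups.

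\begin{proof}[Proof of Theorem~\ref{thm:C}(b)]
As $G$ is torsion-free, it acts freely on $\underline EG$ and we may take $BG=\underline EG/G$. The bundle of an action $\alpha$ is $\underline EG\times_\alpha\Aut(A)$, where $\Aut(A)$ has the point-norm topology. An isomorphism between the bundles of $\alpha$ and $\alpha'$ amounts to a continuous map $\vartheta\colon\underline EG\to\Aut(A)$ with
\begin{equation}\label{eq:bundle}
\vartheta(gx)=\alpha'_g\circ\vartheta(x)\circ\alpha_g^{-1}.
\end{equation}

Such a map is an isomorphism between the two $G\ltimes\underline EG$-algebra structures on $C_0(\underline EG,A)$. It therefore gives an invertible element of $\mathrm{RKK}^G(\underline EG;(A,\alpha),(A,\alpha'))$. By Corollary~\ref{cor:consequences}(b), the functor from $\KK^G$ to $\mathrm{RKK}^G(\underline EG)$ is fully faithful on amenable algebras. So $\alpha$ and $\alpha'$ are $\KK^G$-equivalent, and hence cocycle conjugate.

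Conversely, conjugate actions have isomorphic bundles, so we may assume that $\alpha'_g=\Ad(u_g)\circ\alpha_g$ for a cocycle $u$. Since $A$ is stable, the unitary group of its multiplier algebra is contractible in the strict topology. Let $G$ act on this space by $w\mapsto u_g\alpha_g(w)$. The associated bundle over the paracompact space $BG$ has contractible fiber, so it has a section. This is a strictly continuous map $w$ on $\underline EG$ with $w(gx)=u_g\alpha_g(w(x))$, and $\vartheta(x)=\Ad(w(x))$ satisfies \eqref{eq:bundle}.
\end{proof}

\begin{corollary}
Every countable torsion-free group has exactly one amenable outer action on $\mathcal O_2\otimes\bK$, up to cocycle conjugacy.
\end{corollary}
\begin{proof}
Every countable group has an amenable outer action on some Kirchberg algebra \cite{OS,GS}. Tensoring it with the trivial action on $\mathcal O_2\otimes\bK$ gives existence. By Corollary~\ref{cor:consequences}(c), every amenable action of a torsion-free group on $\mathcal O_2\otimes\bK$ is $\KK^G$-equivalent to $0$. Uniqueness then follows from \cite{GS}.
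\end{proof}

\end{document}
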